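# Global null controllability and input-to-state stabilization of heat equations that blow up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $y_t=y_{xx}+y^3$ can be steered from every initial state to zero, in arbitrarily short time, by a single boundary control. The same holds for focusing nonlinearities of much faster growth, and for every $C^1$ nonlinearity that is $o(|s|\log^2|s|)$. The latter closes, in one dimension, the gap between the exponents $3/2$ and $2$ left by Fernández-Cara and Zuazua. For all these equations we construct a boundary feedback that gives global input-to-state stability with respect to actuator disturbances. In every dimension, we close the gap for the model nonlinearities $\pm s\log^p(1+|s|)$, $p<2$.

## 1. Introduction

Throughout, $f\in C^1(\mathbb R)$, $f(0)=0$, and $\|\cdot\|$ is the supremum norm. We study the boundary control system
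$$y_t=y_{xx}+f(y)\quad(0<x<1),\qquad y(t,0)=0,\quad y(t,1)=u(t).\tag{1}$$
We also study its internally controlled version
$$y_t=\Delta y+f(y)+h\mathbf 1_\omega\ \text{ in }\Omega,\qquad y=0\ \text{ on }\partial\Omega,\tag{2}$$
where $\Omega\subset\mathbb R^n$ is a smooth bounded connected domain and $\omega\subset\Omega$ is open and nonempty.

Mironchenko, Karafyllis and Krstic [MKK] used comparison principles to study input-to-state stability (ISS) of nonlinear parabolic equations with boundary disturbances. Their control application is that, for *linear* $f$, a boundary feedback makes (1) ISS with respect to actuator errors. For which nonlinear $f$ is this possible? One must first know whether any control can prevent blow-up from large data.

### Previous results

- Fernández-Cara and Zuazua [FZ] proved that (2) is globally null controllable in any time if $f(s)=o(|s|\log^{3/2}|s|)$; see also Barbu [Ba]. For each $p>2$ they found an even $f$ with $|f(s)|\sim|s|\log^p|s|$ for which blow-up cannot be prevented. They left the range $3/2\le p\le2$ open, and it is still listed as open in [Vi].
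- Aniţa and Tataru [AT] showed that small-time global null controllability fails for $f(s)=-s\log^p(1+|s|)$ with $p>2$.
- Le Balc'h [LB] obtained global null controllability in *large* time for $f(s)=\pm|s|\log^p(2+|s|)$, $3/2\le p<2$. He notes that the small-time problem remains open and that his sign condition excludes $f(s)=s\log^p(1+|s|)$.
- In one dimension and for general $f$, Coron and Trélat [CT] steer between steady states in the same connected component, in large time.
- Karafyllis and Krstic [KK] obtained global boundary stabilization for a class of superlinear equations that includes Chafee–Infante equations. For power nonlinearities that cause blow-up, the feedbacks of [BMWK] have a restricted region of attraction.

### New results

Call a function $\varphi$ on $[0,\infty)$ *admissible* if one of the following holds as $s\to\infty$:

- **(a)** $\varphi(s)=o(s\log^2s)$;
- **(b)** $\varphi(s)/s\to+\infty$ and $s^2\sup_{0<r\le s}\varphi(r)/r=o(F(s)\log^2F(s))$, where $F(s)=\int_0^s\varphi$.

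The second requirement in (b) limits irregularity, not growth. If $\varphi(s)/s$ increases, it just says $s\,(1/\log F)'\to0$. Our hypothesis is:

**(H)** Both $s\mapsto f(s)$ and $s\mapsto-f(-s)$ are admissible.

It covers:

- every $f=o(|s|\log^2|s|)$;
- $s\log^p(1+|s|)$ for all $p>0$, and $|s|^{q-1}s$ for all $q>1$;
- polynomials of odd degree with positive leading coefficient;
- $e^s-1$, $\sinh s$ and $\sinh(\sinh s)$.

Let $X=\{y\in C[0,1]:y(0)=0\}$. Solutions of (1) are continuous up to the boundary and classical inside. As usual, $\mathcal K_\infty$ is the set of homeomorphisms of $[0,\infty)$.

**Theorem 1.** *Assume (H) and let $T>0$. There is $K\in\mathcal K_\infty$ with the following property. For every $y_0\in X$ there is $u\in C[0,T]$ such that the solution of (1) with $y(0)=y_0$ exists on $[0,T]$ and*
$$y(T)=0,\qquad \|y(t)\|\le K(\|y_0\|)\quad(0\le t\le T).$$
*Likewise, for $\Omega=(0,1)$ and any $\omega$, every $y_0\in L^\infty$ can be steered to zero in time $T$ in (2), with $y$ and $h$ bounded.*

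**Theorem 2.** *Assume (H) and let $T>0$. Consider (1) with the disturbed boundary condition $y(t,1)=u(t)+d(t)$. There are an event-triggered state feedback, which needs no bound on $d$, and $\gamma\in\mathcal K_\infty$ with the following property. For every $y_0\in X$ and every bounded continuous $d$ satisfying the compatibility condition $y_0(1)=u(0)+d(0)$, the closed loop has a unique global solution, and*
$$\|y(t)\|\le K(\|y_0\|)\,\mathbf 1_{t<T}+\gamma(\|d\|)\qquad(t\ge0).$$
*In particular, the closed loop is globally ISS.*

**Theorem 3.** *Let $n$, $\Omega$, $\omega$ and $T>0$ be arbitrary. Suppose that*
$$f(s)=s\,G(\log|s|)+o(|s|\log^{3/2}|s|)\qquad(|s|\to\infty),$$
*where $G\in C^1[0,\infty)$ and $G'(r)=o(r)$. Then every $y_0\in L^\infty(\Omega)$ can be steered to zero in time $T$ in (2), with $y$ and $h$ bounded.*

The case $G=0$ is the growth condition of [FZ]. The choice $G(r)=\pm(1+r^2)^{p/2}$ covers $\pm s\log^p(1+|s|)$ for all $p<2$.

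**Sharpness.** By [AT], the exponent $2$ cannot be increased in (a), and Theorem 3 fails for $-s\log^p(1+|s|)$ with $p>2$.

For polynomials we obtain a complete classification: *(1) is globally null controllable in every time if and only if $\deg f\le1$, or $f$ has odd degree and positive leading coefficient.* Indeed, in the other cases we have $f(s)\le Cs-cs^2$ for $s\ge0$, after possibly replacing $y$ by $-y$. Then $C_1(1-x)^{-2}$ is a supersolution for large $C_1$. Starting from $y_0=-\sin\pi x$, we get $y(t,\frac12)\le4C_1$ for every control. Comparison on $[0,\frac12]$ gives $y(t,\frac14)<0$ on a time interval independent of the control.

We do not settle the critical absorbing case $-s\log^2(1+|s|)$, or power nonlinearities in dimension $n\ge2$.

### Method

For Theorem 1 we extend $y_0$ to $[0,2]$ using $N$ parameters and minimize $\|y(T)\|$. By the theorems of Sturm and Chebyshev, the optimal solution has $N+1$ humps of equal final height. Only $N$ of them can originate in the extension, so one comes from $y_0$ and stays low. If the final height is not small, then most humps must be very high at earlier times. A Lyapunov functional shows that these two facts are incompatible for large $N$.

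Theorem 3 is independent of this argument. Its proof uses the Carleman weight itself as an approximation to $\log|y|$.

## 2. Preliminaries

Put $I=[0,2]$. We use three classical facts.

**(S) Sturm's theorem** [An, Ma]. Let $z_t=z_{xx}+cz$ on $(0,T]\times I$, with homogeneous Dirichlet conditions, $c$ bounded, and $z(0)\not\equiv0$ continuous. Then $z(T)$ has finitely many zeros in $(0,2)$, and at most as many as $z(0)$ has sign changes.

**(C) Alternation theorem** [Ch, Ch. 3]. Let $J$ be a compact interval. Let $\mathcal V\subset C(J)$ be an $N$-dimensional space whose nonzero elements have at most $N-1$ zeros. If $0$ is a best uniform approximation from $\mathcal V$ to $Y\neq0$, then $Y$ takes the values $\pm\|Y\|$ alternately at $N+1$ points.

**(L) Local null controllability** [FI, FZ, AT]. For each $\tau>0$ there are $\varepsilon,C>0$ with the following property. Every state of the Dirichlet problem for $y_t=y_{xx}+f(y)$ on $I$ with $\|y_0\|\le\varepsilon$ can be steered to zero in time $\tau$ by a bounded source supported in $(1,2)$, with $|y|\le C\|y_0\|$.

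For $s\ne0$ put
$$Q(s)=1+\sup_{0<\theta\le1}\Big(\frac{f(\theta s)}{\theta s}\Big)_+ .$$
Hypothesis (H) enters only through the next lemma.

**Lemma 4.** *There is $W\in C^1(\mathbb R)$, with $W(0)=1$ and $sW'(s)>0$ for $s\neq0$, such that, with $g=f-W'$,*
$$W(s)/s^2\to\infty,\qquad g(s)^2+s^2Q(s)=o\big(W(s)\log^2W(s)\big)\qquad(|s|\to\infty).\tag{3}$$

*Proof.* We construct $W$ on each half-line separately, with $W'(0)=0$. Consider $s\ge0$. In case (b), take $W'=f$ for large $s$.

In case (a), put $\ell(s)=\log(e+s)$ and
$$\delta(s)=\sup_{r>s}\max\Big\{\frac{|f(r)|}{r\ell(r)^2},\frac1{\ell(r)}\Big\},\qquad W'(s)=s\,\delta(s)\ell(s)^2 .$$
The function $\delta$ is continuous, nonincreasing, and tends to $0$. Hence $W\ge c\,\delta s^2\ell^2\ge c\,s^2\ell$. Since $|g|\le2W'$, we get $g^2/W\le C\delta\ell^2=o(\log^2W)$. Finally, $Q(s)=o(\log^2s)$. ∎

The main step is the following statement about the uncontrolled equation.

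**Proposition 5.** *Let $M\ge1$, $0<\varepsilon<1$, and $T>0$ with $TQ(\pm2M)\le\frac12$. There is a constant $K_0$ with the following property. Every Lipschitz function $y_0$ on $[0,1]$ with $y_0(0)=y_0(1)=0$ and $|y_0'|\le M$ has a Lipschitz extension to $I$ for which the solution of*
$$y_t=y_{xx}+f(y),\qquad y(t,0)=y(t,2)=0,$$
*exists on $[0,T]$ and satisfies $|y|\le K_0$ and $\|y(T)\|<\varepsilon$.*

Sections 3–5 prove it. We may assume $y_0\not\equiv0$. Note that $|y_0|\le M$.

## 3. The optimal extension and its humps

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For $R\ge2$ put
$$f_R(s)=\chi(W(s)-R)\,f(s).$$
This function is $C^1$ and compactly supported. It equals $f$ where $W\le R$.

Let $S_N$ be the $N$-dimensional space of continuous functions on $I$ that vanish on $[0,1]\cup\{2\}$ and are affine on each of $N+1$ equal subintervals of $[1,2]$. For $a\in S_N$, each component of $\{a\ne0\}$ contains one of the $N$ interior nodes. So there are at most $N$ components.

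Extend $y_0$ by zero, and let $y^a$ solve
$$y_t=y_{xx}+f_R(y),\qquad y(t,0)=y(t,2)=0,\qquad y(0)=y_0+a .$$
By standard regularity, $y^a\in C([0,T];H_0^1)$, and $y_t,y_{xx},y_{xt}$ are continuous on $(0,T]\times I$. The map $a\mapsto y^a(T)\in C(I)$ is $C^1$.

Since $f_R$ is bounded and the heat semigroup is injective, $\|y^a(T)\|\to\infty$ as $\|a\|\to\infty$. **Choose $a$ minimizing $\|y^a(T)\|$**, and write $y=y^a$ and $b=\|y(T)\|$. By (S), $b>0$.

A *hump* is a connected component $D$ of $\{y\ne0\}\subset[0,T]\times I$ that meets $\{t=T\}$. It has a sign $\sigma=\pm1$, time slices $D(t)$, and a height $B(t)=\max_x|y|\mathbf 1_D$, which is continuous in $t$.

**Lemma 6.** *Let $A>0$ and $0\le t<t+\tau\le T$. If $e^{\tau Q(\sigma A)}B(t)<A$, then*
$$B(t+\tau)\le e^{\tau Q(\sigma A)}B(t)\,\min\Big\{1,\frac{|D(t)|}{\sqrt{4\pi\tau}}\Big\}.$$

*Proof.* The function $U=|y|\mathbf 1_D$ is continuous. As long as $B\le A$, it satisfies $U_t\le U_{xx}+Q(\sigma A)U$ wherever it is positive. By the maximum principle, $U(t+r)$ is then at most $e^{rQ(\sigma A)}$ times the convolution of $U(t)$ with the heat kernel of $\mathbb R$ at time $r$. This bound keeps $B<A$ for $0\le r\le\tau$, and it gives the claim. ∎

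In particular, the height of a hump never vanishes, so every hump meets $\{t=0\}$.

**Lemma 7.**

*(i) There are $N+1$ distinct humps $D_0,\dots,D_N$, with alternating signs $\sigma_j$, whose heights satisfy $B_j(T)=b$.*

*(ii) For every $t\in(0,T]$ there is a point $x$ where $y_x(t,x)=0$ and $|y(t,x)|\le2M$.*

*Proof.* (i) The range of the derivative of $a\mapsto y^a(T)$ at the minimizer is
$$\mathcal V=\{z(T):\ z_t=z_{xx}+f_R'(y)z,\ z|_{\partial I}=0,\ z(0)\in S_N\}.$$
By (S), $\dim\mathcal V=N$, and nonzero elements of $\mathcal V$ have at most $N-1$ zeros in $(0,2)$.

Let $Y=y(T)$, and let $J\subset(0,2)$ be a nondegenerate compact interval containing $\{|Y|=b\}$. Suppose that some $z\in\mathcal V$ satisfies $\max_J|Y+z|<b$. Then $zY<0$ on $\{|Y|=b\}$. Hence $\|Y+\theta z\|\le b-c\theta$ for some $c>0$ and all small $\theta>0$, contradicting minimality. So (C) applies and gives points $x_0<\dots<x_N$ at which $Y=\pm b$ alternately.

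Let $D_j$ be the hump containing $(T,x_j)$. Suppose $D_i=D_k$ with $i<k$. Then a path in $D_i$ joins $(T,x_i)$ to $(T,x_k)$. A path in $D_{i+1}$ joins $(T,x_{i+1})$ to $\{t=0\}$. These two paths in the rectangle must meet, which is impossible because the signs are opposite.

(ii) Each $D_j(0)$ is a union of components of $\{y(0)\neq0\}$. At most $N$ of these components lie in $(1,2)$, and the rest lie in $(0,1)$. Hence $D_j(0)\subset(0,1)$ for some $j$, and so $B_j(0)\le M$. Lemma 6 with $A=2M$ gives $B_j\le2M$ on $[0,T]$. Take $x$ at the top of this hump. ∎

The next lemma says that few humps can be low, since low narrow humps would decay below the height $\varepsilon$.

**Lemma 8.** *Suppose $b\ge\varepsilon$. For $\sigma=\pm1$ and $A>0$,*
$$\int_0^{T/2}\sum_{j:\,\sigma_j=\sigma}(A-B_j(t))_+\,dt\le\Gamma_\sigma(A):=C\,A\,\big(Q(\sigma A)+\log(2+A)\big)^{1/2},$$
*where $C$ depends only on $T$ and $\varepsilon$.*

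*Proof.* All heights satisfy $B_j\ge\varepsilon/2$. Otherwise Lemma 6 with $A=1$ would give $B_j(T)<e^{1/2}\varepsilon/2<\varepsilon$. So we may assume $A>\varepsilon/2$.

Fix $s\in(\varepsilon/2,A)$. Using only the $D_j$ of sign $\sigma$, define
$$n_s(t)=\#\{j:B_j(t)<s\},\qquad \Phi(t)=\sum_j\log_+\frac{s}{B_j(t)} .$$
Then $0\le\Phi\le\lambda n_s$, where $\lambda=\log(2+2A/\varepsilon)>1$.

Put $\mu=(A-s)/(4A)$ and $\tau_0=\mu/Q(\sigma A)$. Then $\mu<\frac14$ and $se^\mu<A$. For $\tau\le\tau_0$, Lemma 6 therefore applies to each hump counted by $n_s(t)$. It shows that $\log(s/B_j)$ decreases by at most $\frac14$ between $t$ and $t+\tau$. If $|D_j(t)|\le\sqrt\tau$, this quantity increases by at least $\frac34$, because $\sqrt{4\pi}>e$.

At most $2/\sqrt\tau$ humps have $|D_j(t)|>\sqrt\tau$. The humps not counted by $n_s(t)$ contribute zero to $\Phi(t)$. Writing $\tau=64/\nu^2$, we obtain
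$$\Phi(t+64/\nu^2)-\Phi(t)\ge\tfrac14\big(3n_s(t)-\nu\big)\tag{4}$$
whenever $\nu\ge8\tau_0^{-1/2}$ and $t+64/\nu^2\le T$.

Let $\nu_0=8\tau_0^{-1/2}+24(\lambda/T)^{1/2}$. We claim that
$$\Phi\le\lambda\nu_0\quad\text{on }[0,3T/4].$$
Suppose this fails at $t_0$. Put $\nu_i=(1+\frac1{2\lambda})^i\nu_0$ and $t_{i+1}=t_i+64/\nu_i^2$. Since $\sum_i64/\nu_i^2\le128\lambda/\nu_0^2<T/4$, all $t_i$ are less than $T$. If $\Phi(t_i)\ge\lambda\nu_i$, then $n_s(t_i)\ge\nu_i$, and (4) gives
$$\Phi(t_{i+1})\ge\lambda\nu_i+\nu_i/2=\lambda\nu_{i+1}.$$
Thus $\Phi(t_i)\to\infty$, contradicting $\Phi\le\lambda(N+1)$. This proves the claim.

Now integrate (4) over $[0,T/2]$, with $\nu=\nu_0$ and $\tau=64/\nu_0^2\le T/(8\lambda)$:
$$\frac14\int_0^{T/2}(3n_s-\nu_0)\,dt\le\int_{T/2}^{T/2+\tau}\Phi\,dt\le\frac{T\nu_0}8 .$$
Hence $\int_0^{T/2}n_s\,dt\le T\nu_0$. Finally, integrate in $s$, using
$$\int_{\varepsilon/2}^An_s(t)\,ds=\sum_j(A-B_j(t))_+,\qquad\int_0^A\tau_0^{-1/2}\,ds=4A\sqrt{Q(\sigma A)} .\qquad∎$$

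## 4. A Lyapunov functional

We use a functional of the type introduced by Zelenyak [Ze]. Let $\Lambda$ be a large parameter and assume $R\ge e^{\Lambda+1}$. In this section, $o(\cdot)$ refers to $\Lambda\to\infty$ unless stated otherwise, and is **uniform in $y_0$, $N$ and $R$**.

For $\eta\ge1$ put
$$\psi(\eta)=\frac{\chi(\log\eta-\Lambda)}\eta,\qquad\Psi(\eta)=\int_\eta^\infty\psi .$$
Then
$$(\Lambda-\log\eta)_+\le\Psi(\eta)\le(\Lambda+1-\log\eta)_+.\tag{5}$$
Define
$$\mathcal L(s,p)=p\int_0^p\psi\big(\tfrac{q^2}2+W(s)\big)\,dq+\Psi\big(\tfrac{p^2}2+W(s)\big),\qquad m(s)=\int_0^\infty\psi\big(\tfrac{q^2}2+W(s)\big)\,dq,$$
and
$$H=\tfrac12y_x^2+W(y)\ge1,\qquad E(t)=\int_I\mathcal L(y,y_x)\,dx .$$
The function $E$ is continuous on $[0,T]$.

Since $\Psi(\frac{p^2}2+W)=\int_{|p|}^\infty q\,\psi(\frac{q^2}2+W)\,dq$, we have
$$\max\{|y_x|m(y),\,\Psi(H)\}\le\mathcal L(y,y_x)\le|y_x|m(y)+\Psi(H).\tag{6}$$

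**Lemma 9.** *Let $P(t)=\min\{\Lambda,\max_x\log H(t,x)\}$ and $C_0=\log\max W(\pm2M)$. Then for $t>0$,*
$$E'(t)\le-\tfrac18\big(P(t)-C_0\big)_+^2+o(\Lambda^2).\tag{7}$$

*Proof.* Direct differentiation gives $\mathcal L_{pp}=\psi(H)$ and $\mathcal L_s-p\mathcal L_{ps}=-\psi(H)W'$. Put $r=y_{xx}+W'(y)$. Wherever $\psi(H)\ne0$ we have $f_R(y)=f(y)$, and hence $y_t=r+g(y)$. Since $y_t=0$ on $\partial I$, integration by parts gives
$$E'=-\int_I\psi(H)\,r\,y_t\le-\frac12\int_I\psi(H)r^2+\frac12\int_I\psi(H)g(y)^2 .$$
The last term is at most $\sup\{g^2/W:W\le e^{\Lambda+1}\}$, which is $o(\Lambda^2)$ by (3).

Let $Z=\min\{\Lambda,\log H\}$. Since $H_x=y_xr$ and $y_x^2\le2H$, we have $Z_x^2\le2\psi(H)r^2$ almost everywhere. By Lemma 7(ii), $\min_xZ\le C_0$. The Cauchy–Schwarz inequality therefore gives $\int_IZ_x^2\ge\frac12(P-C_0)_+^2$. ∎

We also need bounds on $m$. For $\eta>1$, define $A_\pm(\eta)>0$ by $W(\pm A_\pm(\eta))=\eta$. By (3),
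$$A_\pm(\eta)=o(\sqrt\eta),\qquad\Gamma_\pm(A_\pm(\eta))=o(\sqrt\eta\,\log\eta)\qquad(\eta\to\infty).$$
Moreover,
$$m(s)\le\frac{\pi}{\sqrt{2W(s)}}\,\mathbf 1_{W(s)\le e^{\Lambda+1}}\le C\int_1^{e^{\Lambda+2}}\mathbf 1_{W(s)<\eta}\,\frac{d\eta}{\eta^{3/2}} .$$
It follows that $m\le3$ and
$$\int_{\mathbb R}m\le C\int_1^{e^{\Lambda+2}}(A_++A_-)\,\frac{d\eta}{\eta^{3/2}}=o(\Lambda).\tag{8}$$
If $b\ge\varepsilon$, the same bound on $m$, Fubini's theorem and Lemma 8 give
$$\int_0^{T/2}\sum_j\int_{B_j(t)}^\infty m(\sigma_js)\,ds\,dt\le C\sum_\pm\int_1^{e^{\Lambda+2}}\Gamma_\pm(A_\pm(\eta))\,\frac{d\eta}{\eta^{3/2}}=o(\Lambda^2).\tag{9}$$
Finally, $a$ has $N+1$ affine pieces on $[1,2]$, so (6) gives
$$E(0)\le3M+(N+1)\int_{\mathbb R}m+\int_I\Psi(H(0,x))\,dx.\tag{10}$$

## 5. Proofs of Proposition 5 and Theorem 1

### Step 1: for large $N$, the final state is small

Suppose $b\ge\varepsilon$. At each time, $|y|$ rises from $0$ to $B_j(t)$ and returns to $0$ within $D_j(t)$. At least $N/2$ of the $D_j$ have each sign. By (6),
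$$E(t)\ge2\sum_j\int_0^{B_j(t)}m(\sigma_js)\,ds\ge N\int_{\mathbb R}m-2\sum_j\int_{B_j(t)}^\infty m(\sigma_js)\,ds .$$
Subtract this from (10). The terms $N\int m$ cancel. By (5), (8) and (9), there is $t_*\in[T/4,T/2]$ with
$$E(0)-E(t_*)\le o(\Lambda^2),$$
uniformly in $N$. Integrating (7) over $[0,t_*]$ gives
$$\int_0^{T/4}(P(t)-C_0)_+^2\,dt=o(\Lambda^2).$$

We can therefore fix $\Lambda=\Lambda_1$, depending only on $f,M,T,\varepsilon$, such that $P(t)<\Lambda_1$ on a subset of $[0,T/4]$ of measure at least $T/8$. At those times, every positive hump has height at most $A:=A_+(e^{\Lambda_1})$. Lemma 8, applied at level $2A$, yields
$$\frac T8\cdot\frac N2\cdot A\le\Gamma_+(2A).$$
Since $A$ does not depend on $N$, we may **fix $N$** so large that this inequality fails. Then $b<\varepsilon$ for every $R\ge e^{\Lambda_1+1}$.

It remains to bound $y$ independently of $R$. From now on, constants may depend on $N$, but not on $R$ or $y_0$.

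### Step 2: the extension is bounded

Put $\delta=1/(2N+2)$. Let $\Lambda$ be large, let $R\ge e^{\Lambda+1}$, and suppose that
$$\|a\|\ge2\max_\pm A_\pm(e^{\Lambda+1}).$$
We have $|a|\ge\|a\|/2$ on an interval of length $\delta$, and $\Psi(H(0,\cdot))$ vanishes there. By (5), (8) and (10),
$$E(0)\le(2-\delta)\Lambda+o(\Lambda)<(2-\delta/2)\Lambda .$$

On the other hand, (5) and (6) give $E(t)\ge2(\Lambda-P(t))$. So whenever $E(t)\le(2-\delta/2)\Lambda$, we have $P(t)\ge\delta\Lambda/4$. For large $\Lambda$, (7) then gives
$$E'(t)\le-\delta^2\Lambda^2/200 .$$
Thus $E$ stays below $(2-\delta/2)\Lambda$ and decreases at this rate throughout $(0,T]$. For a sufficiently large fixed $\Lambda=\Lambda_2$, this contradicts $E(T)\ge0$.

Hence $\|a\|\le C$ for all large $R$.

### Step 3: the solution is bounded

The initial state is now bounded in Lipschitz norm, and $\|y(T)\|<1$. The usual energy identity for $\int_I(\frac12y_x^2-\int_0^yf_R)\,dx$ therefore gives
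$$\int_0^T\|y_t\|_{L^2}^2\,dt\le C.\tag{11}$$

Write $f_R=W_R'+g_R$, where
$$W_R(s)=1+\int_0^s\chi(W-R)\,W',\qquad g_R=\chi(W-R)\,g .$$
We have $1\le W_R\le W$, and $W\le2W_R$ on the support of $g_R$. By (3), for each $\alpha>0$ there is $C_\alpha$, independent of $R$, such that
$$|g_R|\le\sqrt{W_R}\,\big(\alpha\log\sqrt{W_R}+C_\alpha\big).$$

Fix $t>0$. Put $\rho=(\frac12y_x^2+W_R(y))^{1/2}\ge1$ and $\theta=\|y_t(t)\|_{L^1}$. Since $(\rho^2)_x=y_x(y_t-g_R(y))$, we have $|\rho_x|\le|y_t|+|g_R(y)|$. Thus
$$|\partial_x\log(\rho+\theta)|\le\frac{|y_t|}{1+\theta}+\alpha\log(\rho+\theta)+C_\alpha .$$
At the point given by Lemma 7(ii), $\rho\le C$. Gronwall's inequality in $x$, with $e^{2\alpha}=3/2$, now gives
$$\|y_x(t)\|\le C\big(1+\|y_t(t)\|_{L^2}\big)^{3/2}.\tag{12}$$

Fix $t\in[0,T]$. By (11), for each $k\ge0$ there is $t_k\in(0,T]$ with $|t_k-t|\le2^{-k}T$ and $\|y_t(t_k)\|_{L^2}^2\le C2^k$. By (11) and (12),
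$$\|y(t_{k+1})-y(t_k)\|_{L^2}\le C2^{-k/2},\qquad\|y_x(t_k)\|\le C2^{3k/4}.$$
If $v(0)=0$, then $\|v\|^3\le3\|v\|_{L^2}^2\|v_x\|$. Hence
$$\|y(t_{k+1})-y(t_k)\|\le C2^{-k/12}.$$
Also $\|y(t_0)\|\le C$. Summing over $k$ gives $\|y(t)\|\le K_0$, with $K_0$ independent of $R$.

Finally, take $R$ large enough for Steps 1 and 2 and with $R\ge\max W(\pm K_0)$. Then $f_R(y)=f(y)$ everywhere. This proves Proposition 5. ∎

### Proof of Theorem 1

Let $\varepsilon<1$ be given by (L) for the time $T/3$, and let $\|y_0\|\le r$. The control has three stages.

1. For a short time $\tau=\tau(r)\le T/3$, use $u(t)=y_0(1)(1-2t/\tau)_+$. The solution stays bounded by $2r$. By parabolic smoothing, $y(\tau)$ vanishes at both endpoints and $|y_x(\tau)|\le M(r)$.
2. Apply Proposition 5 to $y(\tau)$ on a sufficiently short time interval, of length at most $T/3$. Use as $u$ the trace at $x=1$ of the resulting solution on $I$.
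3. Apply (L) on $I$, and again use the trace at $x=1$. Afterwards put $u=0$.

The control is continuous, $y(T)=0$, and $y$ is bounded in terms of $r$ alone. If $\|y_0\|\le\varepsilon$, we instead reflect $y_0$ evenly about $x=1$ and apply (L) directly, which gives $|y|\le C\|y_0\|$. Together these bounds give $K\in\mathcal K_\infty$.

For internal control, choose $[\alpha,\beta]\subset\omega$ with $\alpha<\beta$. After a short free evolution, the state is continuous and vanishes at both endpoints. Hypothesis (H) is invariant under multiplying $f$ by a positive constant, so the boundary result holds on any interval. Let $y_1$ be a null-controlled solution on $[0,\beta]$, controlled at $\beta$. Let $y_2$ be one on $[\alpha,1]$, controlled at $\alpha$.

Put $y=\theta y_1+(1-\theta)y_2$, where $\theta$ is smooth, equals $1$ near $[0,\alpha]$, and equals $0$ near $[\beta,1]$. Then $h=y_t-y_{xx}-f(y)$ is supported in $\omega$. It is bounded by the interior gradient estimate for $y_1-y_2$, which has zero initial data. ∎

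## 6. Proof of Theorem 2

We track the trajectories of Theorem 1 and suppress the disturbance by high gain, in the spirit of Sontag's finite-dimensional construction [So].

**Lemma 10.** *Given $\ell,T>0$, there is a gain $k=k(\ell,T)$ with the following property. Let $T'\le T$, and let $z$ be a continuous solution on $[0,T']\times[0,1]$ of*
$$z_t=z_{xx}+cz,\qquad z(0,\cdot)=0,\qquad z(t,0)=0,\qquad z(t,1)=\delta(t)-k\mu(t),$$
*where $\mu(t)=\int_0^1z\sin\pi x\,dx$, $|c|\le\ell$ and $|\delta|\le D$. Then $|z|\le3D$.*

*Proof.* Take $k\ge1$. Put
$$w=z(\cdot,1),\qquad q=\int_0^1cz\sin\pi x\,dx,\qquad J=\sup_t\|z(t)\|_{L^1},\qquad Z=D+\ell J.$$
Testing the equation with $\sin\pi x$ gives
$$\mu'=-\pi^2\mu+\pi w+q=-(\pi^2+\pi k)\mu+\pi\delta+q.\tag{13}$$
Hence $k|\mu|\le Z$, $|w|\le D+Z$ and $|\mu'|\le CZ$.

Let $S(t)$ be the Dirichlet heat semigroup and $\Pi(t)$ its Poisson kernel at $x=1$. Then
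$$z(t)=\int_0^t\Pi(t-s)w(s)\,ds+\int_0^tS(t-s)(cz)(s)\,ds.\tag{14}$$
By the method of images, $\|\Pi(t)\|_{L^1}\le Ct^{-1/2}$ and $\|\Pi'(t)\|_{L^1}\le Ct^{-3/2}$.

Insert $\pi w=\mu'+\pi^2\mu-q$ into (14). The contribution of $\mu'$ has $L^1$ norm at most $CZk^{-1/2}$. To see this, use $|\mu'|\le CZ$ where $t-s\le1/k$. Elsewhere, integrate by parts and use $|\mu|\le Z/k$. Thus, with $C=C(T)$,
$$\|z(t)\|_{L^1}\le CZk^{-1/2}+C\ell\int_0^t(t-s)^{-1/2}\|z(s)\|_{L^1}\,ds .$$
The singular Gronwall inequality gives $J\le C_1k^{-1/2}(D+\ell J)$, where $C_1=C_1(\ell,T)$. So $J\le2C_1k^{-1/2}D$ for large $k$.

Finally, (14), the maximum principle and $\|S(t)\|_{L^1\to L^\infty}\le Ct^{-1/2}$ give
$$|z|\le\sup|w|+C\ell J\le2D+(C+1)\ell J\le3D$$
for large $k$. ∎

**The feedback.** For each state in $X$, fix a trajectory given by Theorem 1. The controller has update times $t_i$ and levels $M_i\ge\max\{1,\|y(t_i)\|\}$, starting from $t_0=0$ and $M_0=1+\|y_0\|$.

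At time $t_i$, let $\bar y$ be the chosen trajectory from $y(t_i)$ to zero on $[t_i,t_i+T]$. Put
$$\ell_i=1+\max\{|f'(s)|:|s|\le K(M_i)+M_i\},$$
and apply
$$u(t)=u(t_i)+\bar y(t,1)-\bar y(t_i,1)-k(\ell_i,T)\int_0^1(y-\bar y)(t,x)\sin\pi x\,dx .$$

- If $\|y-\bar y\|$ reaches $M_i$ before time $t_i+T$, the cycle is *aborted*. The first such time is $t_{i+1}$, and $M_{i+1}=\max\{2M_i,\|y(t_{i+1})\|\}$.
- Otherwise the cycle is *completed*. Then $t_{i+1}=t_i+T$ and $M_{i+1}=1+\|y(t_{i+1})\|$.

**Analysis.** During a cycle, $z=y-\bar y$ has zero initial data and boundary value $d(t)-d(t_i)-k\mu(t)$. The contraction principle applied to (13)–(14), with $cz=f(\bar y+z)-f(\bar y)$, gives a unique continuous solution until the cycle ends. Lemma 10 with $D=2\|d\|$ gives
$$\|y(t)-\bar y(t)\|\le6\|d\|,\qquad\|y(t)\|\le K(\|y(t_i)\|)+6\|d\|\qquad(t_i\le t\le t_{i+1}).$$

An abort therefore forces $M_i\le6\|d\|$. Each abort at least doubles the level, so only finitely many can occur in succession. Hence $t_i\to\infty$.

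After a completed cycle, $\|y(t_{i+1})\|\le6\|d\|$. After an aborted one, $\|y(t_{i+1})\|\le K(6\|d\|)+6\|d\|$. Since $t_1\le T$, Theorem 2 follows with
$$\gamma(r)=K\big(K(6r)+6r\big)+6r.\qquad∎$$

## 7. Proof of Theorem 3

Notation in this section is independent of Sections 2–6. Fix $y_0$. It suffices to treat small $T$, since we can put $h=0$ once zero is reached. Put $L=1/T$; here $o(\cdot)$ refers to $L\to\infty$. The free solution $\hat y$ is bounded on $[0,T]$, uniformly for small $T$.

Choose balls $\omega'\Subset\omega_0\Subset\omega_1\Subset\omega$, and put
$$\kappa(t)=\frac T{t(T-t)}\ge4L .$$

### A Carleman estimate with a large, slowly varying potential

We quote the main inequality in the proof of the Fursikov–Imanuvilov estimate [FI], in the form given in [FG, proof of Lemma 1.3]. There we fix $\lambda$ and take $s$ to be a fixed large multiple of $T$.

*There is a positive smooth function $\beta$ on $\overline\Omega$ with the following property. Let $T\le1$ and $w=\mathrm{const}-\beta\kappa$. Let $\varphi$ be smooth on $[0,T]\times\overline\Omega$ and vanish on $\partial\Omega$, and put $q=e^w\varphi$. Then*
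$$e^w(\varphi_t+\Delta\varphi)=M_1q+M_2q+b_0q,$$
*where*
$$M_1q=q_t-2\nabla w\cdot\nabla q+b_1q,\qquad M_2q=\Delta q+(|\nabla w|^2-w_t)q,\qquad|b_0|+|b_1|\le C\kappa .$$
*Moreover, with constants independent of $T$,*
$$\iint M_1q\,M_2q\ge c\iint(\kappa^3q^2+\kappa|\nabla q|^2)-C\iint_{\omega'}(\kappa^3q^2+\kappa|\nabla q|^2).\tag{15}$$

Take $w=6L\max\beta-\beta\kappa$. Then $w\le CL$ everywhere and $w\ge0$ for $T/4\le t\le3T/4$. Also $|\nabla w|+|\Delta w|\le C\kappa$ and $|w_t|\le C\kappa^2$. Define
$$\rho=1+e^w,\qquad V=G(\log\rho).$$
Since $G'(r)=o(r)$,
$$|V|=o(L^2),\qquad|\nabla V|\le o(L)\,\kappa,\qquad|V_t|\le o(L)\,\kappa^2 .$$
Integration by parts therefore gives
$$\Big|\iint M_1q\;Vq\Big|=\Big|\iint\big(-\tfrac12V_t+\operatorname{div}(V\nabla w)+b_1V\big)q^2\Big|\le o(1)\iint\kappa^3q^2 .$$
So (15) remains true, with $c/2$ in place of $c$, when $M_2$ is replaced by $M_2+V$.

Multiplying $(M_2+V)q$ by $\kappa q$ and by a cutoff supported in $\omega_0$ gives, for any $\delta>0$,
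$$\iint_{\omega'}\kappa|\nabla q|^2\le\delta\iint|(M_2+V)q|^2+C_\delta\iint_{\omega_0}\kappa^3q^2 .$$
Now expand $\iint|M_1q+(M_2+V)q|^2$, and absorb the term $b_0q$ using $\kappa\ge4L$. For large $L$ we obtain
$$\iint\kappa^3e^{2w}\varphi^2\le C\iint e^{2w}|\varphi_t+\Delta\varphi+V\varphi|^2+C\iint_{\omega_0}\kappa^3e^{2w}\varphi^2 .$$

By the Riesz representation theorem, as in [FI], each source $F$ with $e^{-w}F\in L^2$ therefore has an associated pair $(v,h_0)$, linear in $F$, such that
$$v_t-\Delta v-Vv=F+h_0\mathbf 1_{\omega_0},\qquad v|_{\partial\Omega}=0,\qquad v(0)=v(T)=0,$$
and
$$\|e^{-w}v\|_{L^2}+\|\kappa^{-3/2}e^{-w}h_0\|_{L^2}\le CL^{-3/2}\|e^{-w}F\|_{L^2}.\tag{16}$$

Let $\mathcal O=(0,T)\times(\Omega\setminus\overline\omega_1)$. Since $w\le CL-c\kappa$, we have $|\nabla\log\rho|\le CL$ and $|\partial_t\log\rho|\le CL^2$. Thus $\rho$ varies by a bounded factor on parabolic cylinders of radius $1/L$. Such cylinders around points of $\mathcal O$ avoid $\omega_0$, and $|V|\le L^2$. The rescaled local boundedness estimate, valid up to the parabolic boundary where $v=0$, gives
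$$\|v/\rho\|_{L^\infty(\mathcal O)}\le C\big(L^{(n+2)/2}\|v/\rho\|_{L^2}+L^{-2}\|F/\rho\|_{L^\infty}\big).\tag{17}$$

### The fixed point

Let $\zeta(t)$ be a smooth cutoff equal to $1$ on $[0,T/4]$ and $0$ on $[3T/4,T]$, with $|\zeta'|\le CL$. Put $z=\zeta\hat y$. Then $z+v$ solves the nonlinear equation on $\mathcal O$ exactly when
$$v_t-\Delta v-Vv=F(v):=f(z+v)-Vv-\zeta f(\hat y)-\zeta'\hat y\quad\text{on }\mathcal O .$$
Extend $F(v)$ by zero outside $\mathcal O$. Consider the closed convex set
$$\mathcal C=\{v\in L^2(\mathcal O):\ \|e^{-w}v\|_{L^2}\le1,\ |v|\le L^{n+2}\rho\}.$$
We claim that, uniformly for $v\in\mathcal C$,
$$|F(v)|\le o(L^{3/2})\,(|v|+e^w).\tag{18}$$

For $2\le|s|\le2L^{n+2}\rho$, the hypothesis on $f$ gives
$$|f(s)-Vs|\le o(L^{3/2})|s|+o(L)\,|s|\,\big|\log(|s|/\rho)\big| .$$
The factor $|s|\,|\log(|s|/\rho)|$ is at most $\rho$ if $|s|\le\rho$, and at most $C|s|\log L$ otherwise. Hence
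$$|f(s)-Vs|\le o(L^{3/2})(|s|+\rho).$$
This also holds for $|s|\le2$, because $|V|\le C+o(L)\log\rho\le o(L)\rho$.

Where $w\ge0$, we have $\rho\le2e^w$. The remaining terms $Vz$, $\zeta f(\hat y)$ and $\zeta'\hat y$ are $O(L\rho)$, so (18) holds there.

Where $w<0$, we have $\zeta\in\{0,1\}$, $\zeta'=0$, $|V|\le C$ and $|v|\le2L^{n+2}$. Therefore
$$|F(v)|=|f(z+v)-f(z)-Vv|\le C(\log L)^2|v| .$$
Here we use the local Lipschitz bound on $f$ if $|v|\le1$, and its growth bound otherwise. This proves (18).

For $v\in\mathcal C$, let $\tilde v$ be the controlled solution associated with the source $F(v)$. By (16)–(18),
$$\|e^{-w}\tilde v\|_{L^2}=o(1),\qquad\|\tilde v/\rho\|_{L^\infty(\mathcal O)}\le C\big(L^{(n+2)/2}+L^{n+3/2}\big).$$
So $v\mapsto\tilde v|_{\mathcal O}$ maps $\mathcal C$ into itself for large $L$. Fix such an $L$.

The image is relatively compact in $L^2$, because $F(v)$ and $h_0$ are bounded in $L^2$. The map is also continuous. Indeed, if $v_k\to v$ in $\mathcal C$, then $e^{-w}F(v_k)$ is bounded in $L^2$ and converges in measure, hence weakly. By linearity and compactness, $\tilde v_k\to\tilde v$ strongly. Schauder's theorem gives a fixed point $v$.

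Finally, let $\theta(x)$ be smooth, equal to $0$ near $\overline\omega_1$, and equal to $1$ outside a compact subset of $\omega$. The function $y=z+\theta v$ is bounded, with $y(0)=y_0$ and $y(T)=0$. The source $h=y_t-\Delta y-f(y)$ is supported in $\omega$. It is bounded because $v$ and $v_t-\Delta v$ are bounded on $\mathcal O$ and $v(0)=0$, so that $\nabla v$ is bounded on the support of $\nabla\theta$. ∎
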